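\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\dist}{{\rm dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A dual action inequality and the non-minimality of flat discs for the Holmes--Thompson volume in dimensions at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an inequality for Clarke's dual action functional of three convex shears of the plane, valid under all twisted boundary conditions at once. We use it to show that every smooth reversible Finsler metric in dimension $n\ge3$ can be changed inside a small ball so that its Holmes--Thompson volume decreases while no distance between points outside the ball decreases. Consequently, for every $n\ge3$ there is a normed space in which a flat $n$-disc does not minimize area among embedded discs with the same boundary. This gives negative answers to the minimality problem for flats and to the filling volume and volume growth problems of Burago and Ivanov, who answered them positively for $n=2$.
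\end{abstract}

\tableofcontents

\section{Introduction and main results}\label{sec:1}

In this paper all norms are symmetric and all manifolds are connected. A \textsf{Finsler metric} on a manifold $M$ is a function $F:TM\to[0,\infty)$ which is a norm on each tangent space, is smooth off the zero section, and is such that $F^2$ has positive definite fibre Hessian there. We write $L_F$ and $d_F$ for the associated length and distance, and
$$
D^*_xF=\{\xi\in T_x^*M\,|\,\xi(v)\le F(v)\;\forall v\in T_xM\}
$$
for the dual unit ball. If $\dim M=n$, the \textsf{Holmes--Thompson volume} is given in local coordinates by
\begin{equation}\label{e:HT}
\vol(U,F)=\frac1{\kappa_n}\int_U{\rm Leb}(D_x^*F)\,dx,
\end{equation}
where $\kappa_n$ is the volume of the Euclidean unit ball in $\R^n$. Up to the factor $\kappa_n$ it is the symplectic volume of the dual unit ball bundle, and for Riemannian metrics it is the usual volume. Formula (\ref{e:HT}) makes sense for any continuous field of norms. Applied to the induced norms, it defines the \textsf{Holmes--Thompson area} of a submanifold of a normed space.

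Fix $n\ge2$. Burago and Ivanov \cite{BI02} studied the following questions. The first goes back to the work of Busemann in the 1950s; see \cite{BES63, Th96, AT04}.
\begin{description}
\item[(Q1)] (Minimality of flats.) Does a disc in an $n$-dimensional affine subspace of a finite-dimensional normed space have the least area among all immersed $n$-discs with the same boundary?
\item[(Q2)] (Filling volume.) Let $B$ be a ball in an $n$-dimensional normed space, and let $F$ be a Finsler metric on $B$ with $d_F(x,y)\ge\|x-y\|$ for all $x,y\in\partial B$. Is $\vol(B,F)\ge\vol(B,\|\cdot\|)$?
\item[(Q3)] (Volume growth.) Is the volume of a Finsler $n$-torus at least that of the flat torus with the same stable norm?
\end{description}
They showed that these questions are equivalent and that the answer is positive for $n=2$. Ivanov \cite{Iv11} extended the filling inequality to all Finsler $2$-discs with minimizing geodesics. The answer to (Q1) is also positive in codimension one (see \cite{AT04}). For Riemannian metrics there are sharp filling and volume growth inequalities in all dimensions \cite{Gr83, BI95, BI10}, and volume is monotone with respect to boundary distances in a smooth neighbourhood of a simple Finsler metric \cite{Iv13}.

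In the negative direction, the Holmes--Thompson density need not extend to a convex function on the exterior power \cite{BES63}, and (Q1) fails for $n=2$ if discs are replaced by chains with rational coefficients \cite{BI02}. As the case $n=2$ shows, such examples do not decide the problem for discs. To our knowledge (Q1)--(Q3) have remained open for every $n\ge3$. We answer them in all these dimensions.

Our starting point is the work of Jin and Lu \cite{JL23}. Extending a theorem of Artstein-Avidan and Ostrover \cite{AAO08}, they proved a Brunn--Minkowski inequality by means of Clarke's dual action principle \cite{Cl79} for paths whose endpoints are related by a symplectic matrix $\Psi$. Their argument rests on the form of the dual functional: the Hamiltonian enters only through the integral of a convex function of the velocity, and the other term is the symplectic area. We use the same feature to read the dual functional as the action of a \emph{Lagrangian} system. A lower bound valid for every boundary condition then becomes a lower bound for distances, while the mean value of the Hamiltonian governs the volume. The results are stated in the next two subsections.

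\subsection{Decreasing the volume without creating shortcuts}

Our principal result is local and applies to every Finsler metric.

\begin{theorem}\label{th:main}
Let $(M,F)$ be a Finsler manifold of dimension $n\ge3$, let $x_0$ be an interior point, and let $B$ be the closed metric ball about $x_0$ of a sufficiently small radius. For every $\epsilon>0$ there is a Finsler metric $F'$ on $M$ with the following properties.
\begin{description}
\item[(i)] $F'=F$ outside a compact subset of ${\rm Int}(B)$, and $(1-\epsilon)F\le F'\le(1+\epsilon)F$.
\item[(ii)] Every piecewise smooth path $\gamma$ with endpoints in $M\setminus{\rm Int}(B)$ is homotopic with fixed endpoints to a path $\bar\gamma$ with $L_F(\bar\gamma)\le L_{F'}(\gamma)$. In particular $d_{F'}\ge d_F$ on $M\setminus{\rm Int}(B)$.
\item[(iii)] $\vol(B,F')<\vol(B,F)$.
\end{description}
\end{theorem}

Thus no compact Finsler manifold with boundary of dimension at least three is a minimal filling of its boundary among Finsler metrics. The answer to (Q2) is negative for every norm on $\R^n$, $n\ge3$, which is a Finsler metric in the above sense. This includes the Euclidean norm.

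\subsection{Flat discs, tori and systoles}

The second main result answers (Q1).

\begin{theorem}\label{th:flat}
For every $n\ge3$ there are an integer $N$, an $n$-disc $\Delta_0$ in an $n$-dimensional linear subspace of $\ell_\infty^N$, and a smoothly embedded $n$-disc $\Delta_1\subset\ell_\infty^N$ which coincides with $\Delta_0$ near the boundary, such that $\Delta_1$ has strictly smaller Holmes--Thompson area than $\Delta_0$. The disc $\Delta_1$ is a graph over $\Delta_0$.
\end{theorem}

For a Finsler metric $F$ on $\mathbb T^n=\R^n/\Z^n$, the \textsf{stable norm} is $\|v\|_F=\lim_{k\to\infty}\tilde d_F(0,kv)/k$, where $\tilde d_F$ is the distance of the lifted metric on $\R^n$. For a closed Finsler manifold which is not simply connected, ${\rm sys}(F)$ denotes the least length of a noncontractible loop.

\begin{corollary}\label{cor:tori}
Let $n\ge3$.
\begin{description}
\item[(i)] There is a Finsler metric $F'$ on $\mathbb T^n$ with $\vol(\mathbb T^n,F')<\vol(\mathbb T^n,\|\cdot\|_{F'})$.
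\item[(ii)] On a closed $n$-manifold which is not simply connected, no Finsler metric is a local maximizer of ${\rm sys}^n/\vol$ in the $C^0$ topology. In particular, the round metric on $\R P^n$ is not optimal among Finsler metrics.
\end{description}
\end{corollary}

\begin{remark}
\begin{description}
\item[(i)] The restriction $n\ge3$ is necessary in all these statements, by \cite{BI02} and by the Finsler version of Pu's inequality in \cite{Iv11}.
\item[(ii)] We make no claim about Riemannian competitors or about the Busemann--Hausdorff volume, and we do not estimate the least possible $N$ in Theorem~\ref{th:flat}.
\item[(iii)] Besides \cite{JL23}, several earlier ideas have influenced the proof. Haim-Kislev \cite{HK19} reduced the dual functional of a polytope to finitely many variables, and the counterexample of Haim-Kislev and Ostrover \cite{HO24} to Viterbo's conjecture showed that piecewise linear convex data can violate a sharp inequality between action and volume. Three periodic waves in linearly dependent directions occur in \v Sver\'ak's example \cite{Sv92}. Plugs which lower the contact volume were used by Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{ABHS18}; here the plug must also preserve fibrewise convexity and control the lengths of all paths through it. None of these results is used in the proofs.
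\end{description}
\end{remark}

\noindent{\bf Organization of the paper.}
Section~\ref{sec:2} contains the dual action inequality and its Hamilton--Jacobi form. In Section~\ref{sec:3} we turn it into a compactly supported perturbation of a free particle and prove Theorem~\ref{th:main}. Theorem~\ref{th:flat} and Corollary~\ref{cor:tori} are deduced in Section~\ref{sec:4}.

\section{The dual action functional of three shears}\label{sec:2}

On $\R^2$ let $J(x_1,x_2)=(-x_2,x_1)$ and $\omega(x,y)=Jx\cdot y=x_1y_2-x_2y_1$. For convex Hamiltonians $h_t$ on $\R^2$, $0\le t\le3$, with Legendre transforms $h_t^*$, Clarke's dual functional is
\begin{equation}\label{e:Clarke}
z\mapsto\int_0^3h_t^*(-J\dot z)\,dt-\frac12\int_0^3\omega(z,\dot z)\,dt .
\end{equation}
Put $e_1=(1,0)$, $e_2=(0,1)$ and $e_3=(-1,-1)$, so that
$$
e_1+e_2+e_3=0,\qquad\omega(e_1,e_2)=\omega(e_2,e_3)=\omega(e_3,e_1)=1 .
$$
Whenever a formula contains both a time $t$ and an unspecified index $i$, it is understood that $t\in(i-1,i)$, $i\in\{1,2,3\}$.

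\begin{definition}
A Lipschitz path $z:[0,3]\to\R^2$ is \textsf{admissible} if $\dot z(t)=s(t)e_i$ a.e. for some $s\in L^\infty([0,3])$.
\end{definition}

If $f_i:\R\to\R$ are convex and $h_t(x)=f_i^*(\omega(x,e_i))$, then $h_t^*(-Jv)$ equals $f_i(s)$ for $v=se_i$ and is infinite for $v\notin\R e_i$. On admissible paths (\ref{e:Clarke}) is therefore
\begin{equation}\label{e:I}
I(z)=\int_0^3f_i(s(t))\,dt-\frac12\int_0^3\omega(z,\dot z)\,dt .
\end{equation}

\subsection{An inequality for all boundary conditions}

Fix the numbers
$$
a=\frac{63}{500},\qquad a_1=a_3=a,\qquad a_2=\frac34,\qquad D=a_1+a_2+a_3-1=\frac1{500},
$$
and note that $a>1/8$. Define continuous $1$-periodic functions $g$ and $k$ by
$$
g(y)=\frac{y(1-y)}2\quad(0\le y\le1),\qquad
k(y)=\begin{cases}-\frac34y^2,&|y|\le\frac25,\\[2pt]
-\frac3{25}+\frac34\left(y-\frac25\right)\left(\frac35-y\right),&\frac25\le y\le\frac35.\end{cases}
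$$
Let $Y=\{\pm\frac25\}+\Z$. We need three elementary facts.

First, $y^2/2+g(y)$ is the piecewise affine interpolation of $y^2/2$ at the points of $\Z$, and $3y^2/4+k(y)$ is that of $3y^2/4-3/25$ at the points of $Y$. Both functions are thus convex.

Second, $k\ge-g$. Indeed, $3y^2/4\le|y|(1-|y|)/2$ for $|y|\le2/5$, while $k\ge-3/25\ge-g$ on $[2/5,3/5]$.

Third, $g(y)$ is a concave increasing function of $\dist(y,\Z)$ which vanishes at $0$. So $g$ is subadditive. It is also $\frac12$-Lipschitz, and hence
\begin{equation}\label{e:gk}
g(y_1)+k(y_2)+g(y_3)\ge g(y_1+y_3)-g(y_2)\ge-\tfrac12|y_1-y_2+y_3| .
\end{equation}

Now define periodic Lipschitz functions $G_i$, and functions $f_i$, by
$$
G_1(s)=G_3(s)=\frac{g(as)}a,\qquad G_2(s)=\frac{k(s/4)}a+8D,\qquad f_i(s)=\frac{a_i}2s^2+G_i(s).
$$
All $f_i$ are convex. For $i=1,3$ this is the first fact above. For $i=2$ it follows from $a>1/8$ and
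$$
f_2(4y)=\Big(6-\frac3{4a}\Big)y^2+\frac1a\Big(\frac34y^2+k(y)\Big)+8D .
$$
From now on $I$ is the functional (\ref{e:I}) for these $f_i$, and $I_0$ is the same functional with $a_is^2/2$ in place of $f_i(s)$.

\begin{proposition}\label{prop:dual}
For every admissible path $z$ there is an admissible path $\bar z$ with the same endpoints such that $I(z)\ge I_0(\bar z)$.
\end{proposition}

\begin{proof}
Let $s_i=\int_{i-1}^is(t)\,dt$ and ${\bf s}=(s_1,s_2,s_3)$. Since $z(i)=z(0)+\sum_{j\le i}s_je_j$,
$$
\int_0^3\omega(z,\dot z)\,dt=\sum_is_i\,\omega(z(i-1),e_i)=\omega(z(0),z(3))+s_1s_2+s_2s_3-s_1s_3 .
$$
Put $Q({\bf s})=\frac12\sum_ia_is_i^2-\frac12(s_1s_2+s_2s_3-s_1s_3)$. Jensen's inequality gives
$$
I(z)\ge Q({\bf s})+\sum_iG_i(s_i)-\frac12\omega(z(0),z(3)).
$$
For $\tau\in\R$ we have
$$
Q({\bf s}+\tau(1,1,1))=Q({\bf s})+\tau m+\frac D2\tau^2,\qquad\hbox{where}\quad m=as_1-\frac{s_2}4+as_3 .
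$$
Let $\bar z$ start at $z(0)$ and have velocity $(s_i-m/D)e_i$ on $(i-1,i)$. It ends at $z(3)$ because $\sum_ie_i=0$, and
$$
I_0(\bar z)=Q({\bf s})-\frac{m^2}{2D}-\frac12\omega(z(0),z(3)).
$$
By (\ref{e:gk}) and $a>1/8$ we have $\sum_iG_i(s_i)\ge-4|m|+8D$. Therefore
$$
I(z)-I_0(\bar z)\ge\frac{m^2}{2D}-4|m|+8D=\frac{(|m|-4D)^2}{2D}\ge0 .
$$
\end{proof}

In particular $\inf I\ge\inf I_0$ under any boundary condition $z(3)=\Psi z(0)$. This would be automatic if the Hamiltonian of $I$ were pointwise smaller than that of $I_0$. The next lemma shows that it is instead \emph{larger} on average. Define
\begin{equation}\label{e:R}
R_i(x)=\sup_{s\in\R}\Big(-\frac{a_i}2(s-x)^2-G_i(s)\Big)=f_i^*(a_ix)-\frac{a_i}2x^2 .
\end{equation}
The substitution $s=x+w$ shows that $R_i$ is periodic and Lipschitz. Moreover $R_i(x)+a_ix^2/2$ is convex. We write $\langle\,\cdot\,\rangle$ for the mean value of a periodic function.

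\begin{lemma}\label{lem:mean}
$\langle R_1\rangle+\langle R_2\rangle+\langle R_3\rangle>0$.
\end{lemma}

\begin{proof}
Restrict the supremum in (\ref{e:R}) to $as\in\Z$ for $i=1,3$, and to $s/4\in Y$ for $i=2$. This gives
$$
R_1(x)=R_3(x)\ge-\frac{\dist(ax,\Z)^2}{2a},\qquad R_2(x)\ge-6\,\dist(x/4,Y)^2+\frac3{25a}-8D .
$$
Over an interval of length $l$, the squared distance to its endpoints has integral $l^3/12$. So $\dist(\cdot,\Z)^2$ has mean $1/12$, and $\dist(\cdot,Y)^2$ has mean $((4/5)^3+(1/5)^3)/12=13/300$. Hence
$$
\sum_i\langle R_i\rangle\ge\frac1a\Big(\frac3{25}-\frac1{12}\Big)-\frac{13}{50}-8D=\frac{55}{189}-\frac{69}{250}>\frac1{100}.
$$
\end{proof}

\subsection{Removing the area term by a twist}

Let $\Phi_t$ be the linear flow of the Hamiltonian $\omega(x,e_i)^2/(2a_i)$, whose dual functional is $I_0$. Explicitly, $\Phi_0={\rm id}$ and
\begin{equation}\label{e:Phi}
\Phi_tq=\Phi_{i-1}q+(t-i+1)(\beta_i\cdot q)e_i\qquad(i-1\le t\le i),
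\end{equation}
where the nonzero vector $\beta_i\in\R^2$ is defined by
$$
a_i\,\beta_i\cdot q=\omega(\Phi_{i-1}q,e_i)=\omega(\Phi_tq,e_i).
$$
We choose a twist $\Psi$ for which the boundary value problem $x(t)=\Psi x(0)$ of this flow has only the zero solution for all $t\in[0,3]$. The determinant below is the analogue of the function $\det(\Psi-e^{sJ})$ used in \cite{JL23}.

\begin{lemma}\label{lem:twist}
If $\vartheta>0$ is small and $\Psi=e^{-\vartheta J}$, then $\det(\Phi_t-\Psi)>0$ for all $t\in[0,3]$.
\end{lemma}

\begin{proof}
Both matrices have determinant one, so $\det(\Phi_t-\Psi)=2-{\rm tr}(e^{\vartheta J}\Phi_t)$. By (\ref{e:Phi}) this is affine on each $[i-1,i]$, and it suffices to consider $t=0,1,2,3$. We compute
$$
\Phi_1=\begin{pmatrix}1&-\frac1a\\0&1\end{pmatrix},\qquad
\Phi_2=\begin{pmatrix}1&-\frac1a\\ \frac43&1-\frac4{3a}\end{pmatrix},\qquad
\Phi_3=\Phi_2+\frac1a\begin{pmatrix}1&-1\\1&-1\end{pmatrix}\Phi_2 .
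$$
Thus ${\rm tr}(e^{\vartheta J})=2\cos\vartheta<2$ and ${\rm tr}(e^{\vartheta J}\Phi_1)=2\cos\vartheta-a^{-1}\sin\vartheta<2$. The other two cases follow by continuity in $\vartheta$ from
$$
{\rm tr}\,\Phi_2=2-\frac4{3a}<2,\qquad{\rm tr}\,\Phi_3=2-\frac{8a-1}{3a^2}<2 .
$$
\end{proof}

Fix such a $\Psi$ and put $b(t)=(\Phi_t-\Psi)^{-1}e_i$. This function is bounded, and smooth on each $(i-1,i)$.

\begin{lemma}\label{lem:change}
The substitution $z(t)=(\Phi_t-\Psi)q(t)$ is a bijection between admissible paths $z$ and Lipschitz paths $q$ satisfying $\dot q=u(t)b(t)$ with $u\in L^\infty$. Under it $s=u+\beta_i\cdot q$, and
\begin{equation}\label{e:change}
I_0(z)=\int_0^3\frac{a_i}2u^2\,dt-\frac12\Big[\omega(z,\Psi q)\Big]_0^3,\qquad
I(z)=I_0(z)+\int_0^3G_i(u+\beta_i\cdot q)\,dt .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{e:Phi}), $\dot z=(\Phi_t-\Psi)\dot q+(\beta_i\cdot q)e_i$. This proves everything except the formula for $I_0$. Put $x=\Phi_tq$ and $y=\Psi q$. Then
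$$
z=x-y,\qquad\omega(x,e_i)=a_i(s-u),\qquad\Phi_t\dot q=\dot y+ue_i .
$$
Since $\Phi_t$ and $\Psi$ are symplectic, $\omega(x,\dot y+ue_i)=\omega(q,\dot q)=\omega(y,\dot y)$, that is, $\omega(z,\dot y)=-a_iu(s-u)$. Also
$$
\omega(\dot z,y)=-s\,\omega(x-z,e_i)=\omega(z,\dot z)-a_is(s-u).
$$
Adding these identities gives $\frac d{dt}\omega(z,y)=\omega(z,\dot z)-a_i(s^2-u^2)$. Integration completes the proof.
\end{proof}

Let $d\ge2$, and regard $b(t)$ and $\beta_i$ as vectors in $\R^2\times\{0\}\subset\R^d$. For $q,p\in\R^d$ put
$$
T(t,p)=\frac{(b(t)\cdot p)^2}{2a_i},\qquad\ell(t,q,p)=\frac{b(t)\cdot p}{a_i}+\beta_i\cdot q .
$$
Completing the square and using (\ref{e:R}), we find
\begin{equation}\label{e:Ham}
\sup_{u\in\R}\Big(u\,b(t)\cdot p-\frac{a_i}2u^2-G_i(u+\beta_i\cdot q)\Big)=T(t,p)+R_i(\ell(t,q,p)).
\end{equation}
The usual value function of optimal control converts Proposition~\ref{prop:dual} into Hamilton--Jacobi inequalities for this Hamiltonian. Below, $\nabla$ denotes the gradient in $q$.

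\begin{proposition}\label{prop:HJ}
There is a constant $\Lambda$ with the following property. For every $P\in\R^d$ there is a Lipschitz function $v_P$ on $[0,3]\times\R^d$ such that $v_P(0,\cdot)=0$, $v_P(3,\cdot)\ge0$, and almost everywhere
$$
|\nabla v_P|\le\Lambda,\qquad|\partial_tv_P|\le\Lambda(1+|P|),
$$
\begin{equation}\label{e:HJ}
\partial_tv_P+T(t,P+\nabla v_P)+R_i\big(\ell(t,q,P+\nabla v_P)\big)\le T(t,P).
\end{equation}
\end{proposition}

\begin{proof}
Consider the running cost
\begin{eqnarray*}
c_P(t,q,u)&=&\frac{a_i}2\Big(u-\frac{b(t)\cdot P}{a_i}\Big)^2+G_i(u+\beta_i\cdot q)\\
&=&\frac{a_i}2u^2+G_i(u+\beta_i\cdot q)-u\,b(t)\cdot P+T(t,P).
\end{eqnarray*}
Let $v_P(t,q)$ be the infimum of $\int_0^tc_P(\tau,\gamma(\tau),u(\tau))\,d\tau$ over $u\in L^\infty([0,t])$, where $\dot\gamma=ub$ and $\gamma(t)=q$. It is finite because the $G_i$ are bounded, and $v_P(0,\cdot)=0$.

The last $d-2$ coordinates of $\gamma$ are constant. The boundary term in (\ref{e:change}) and the integral $\int_0^3u\,b\cdot P\,dt=P\cdot(\gamma(3)-\gamma(0))$ depend only on the endpoints. So by Proposition~\ref{prop:dual} and Lemma~\ref{lem:change}, for each pair $(\gamma,u)$ on $[0,3]$ there is a pair $(\bar\gamma,\bar u)$ with the same endpoints such that
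$$
\int_0^3c_P(t,\gamma,u)\,dt\ge\int_0^3\frac{a_i}2\Big(\bar u-\frac{b\cdot P}{a_i}\Big)^2dt\ge0 .
$$
Hence $v_P(3,\cdot)\ge0$.

Translating $\gamma$ while keeping $u$ shows that $v_P(t,\cdot)$ is Lipschitz with constant $\Lambda_0=\sum_i|\beta_i|\,{\rm Lip}(G_i)$. Let $\Gamma=\max_i\sup|G_i|$ and $0\le t<t'\le3$. Using the control $u=b\cdot P/a_i$ on $[t,t']$, we get
$$
v_P(t',q)\le v_P(t,q)+C(1+|P|)(t'-t),
$$
with $C$ independent of $P$. Conversely, the cost of any pair $(\gamma,u)$ on $[0,t']$ ending at $q$ is at least
$$
v_P(t,q)+\int_t^{t'}\Big(\frac{a_i}2\Big(u-\frac{b\cdot P}{a_i}\Big)^2-\Gamma-\Lambda_0|u||b|\Big)d\tau\ge v_P(t,q)-C(1+|P|)(t'-t).
$$
This proves the Lipschitz bounds.

Finally, let $(t,q)$, $t\notin\Z$, be a point at which $v_P$ is differentiable. Extending paths beyond time $t$ by a constant control $u$ gives
$$
\partial_tv_P+u\,b(t)\cdot\nabla v_P\le c_P(t,q,u)\qquad\forall u\in\R .
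$$
By (\ref{e:Ham}) this is (\ref{e:HJ}).
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:3}

\subsection{A compactly supported model}

The Hamiltonian (\ref{e:Ham}) is degenerate and nonsmooth, and its periodic part does not have compact support. The strict inequality in Lemma~\ref{lem:mean} leaves room to correct this.

\begin{proposition}\label{prop:plug}
For every $d\ge2$ there are a positive definite quadratic form $H_0$ on $\R^d$, a function $W\in C_c^\infty(\R\times\R^d\times\R^d)$ of $(t,q,p)$, a compact box $Z\subset\R\times\R^d$, and positive constants $\rho_1,\sigma,L$ such that:
\begin{description}
\item[(a)] the Hessian of $H_0(p)+W(t,q,p)$ in $p$ is everywhere positive definite;
\item[(b)] $\int W\,dt\,dq\,dp>0$;
\item[(c)] $W(t,q,p)\le0$ if $(t,q)\notin Z$ or $|p|\ge\rho_1$;
\item[(d)] for each $P$ with $|P|\le\rho_1+1$ there is an $L$-Lipschitz function $U_P$ on $\R\times\R^d$ which vanishes outside $Z$ and satisfies
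$$
\partial_tU_P+H_0(P+\nabla U_P)+W(t,q,P+\nabla U_P)\le H_0(P)-\sigma\qquad\hbox{a.e. on }Z.
$$
\end{description}
\end{proposition}

\begin{proof}
All cutoff functions below are smooth and take values in $[0,1]$. We write $\mathcal C_N=[-N,N]^d$. There are four steps.

\medskip
\noindent{\bf Step 1}.\quad{\it Smoothing.}
For $0<\lambda<1$ let $\varphi_\lambda\ge0$ be a mollifier supported in $[-\lambda,\lambda]$. Put
$$
\widetilde R_i=(1-\lambda)\,R_i*\varphi_\lambda-C_0\lambda,\qquad C_0=1+\max_i\big(\sup|R_i|+{\rm Lip}(R_i)\big).
$$
These functions are smooth and periodic. By Lemma~\ref{lem:mean} we may fix $\lambda$ so small that
\begin{equation}\label{e:smooth}
\widetilde R_i\le R_i-\lambda,\qquad\widetilde R_i''\ge-(1-\lambda)a_i,\qquad\mu:=\sum_i\langle\widetilde R_i\rangle>0 .
\end{equation}

\noindent{\bf Step 2}.\quad{\it Cutting off the periodic term in $p$.}
Let $K=\max_i\sup|\widetilde R_i|$. Choose $\eta\in(0,1)$ and cutoff functions $\chi_\pm$ on $\R^d$ such that $\chi_-$ is supported in $\{|p|<1\}$, $\chi_+$ is supported in $\{|p|<2\}$, $\chi_+=1$ on $\{|p|\le1+\eta\}$, and
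\begin{equation}\label{e:mu0}
\mu_0:=(\mu-3K)\int\chi_++3K\int\chi_->0 .
\end{equation}
This is possible because both integrals can be made arbitrarily close to $\kappa_d$. For $\rho>1$ put $\varepsilon=\rho^{-3/2}$ and
$$
T_\varepsilon(t,p)=T(t,p)+\frac\varepsilon2|p|^2,\qquad
S_1(t,q,p)=\chi_+(p/\rho)\big(\widetilde R_i(\ell(t,q,p))-K\big)+K\chi_-(p/\rho).
$$
Then
\begin{equation}\label{e:S1}
S_1\le\widetilde R_i(\ell)\quad\hbox{for }|p|\le(1+\eta)\rho,\qquad S_1\le0\quad\hbox{for }|p|\ge\rho .
\end{equation}
Let $\xi$ be a unit vector and $c=|b(t)\cdot\xi|$. By (\ref{e:smooth}), with constants $C,C'$ independent of $\rho$,
$$
D_p^2(T_\varepsilon+S_1)[\xi,\xi]\ge\varepsilon+\frac{\lambda c^2}{a_i}-\frac{Cc}\rho-\frac C{\rho^2}\ge\varepsilon-\frac{C'}{\rho^2}.
$$
Fix $\rho$ so large that the right side is at least $\varepsilon/2$, that $\Lambda\le\eta\rho$, and that $\varepsilon(\rho\Lambda+\Lambda^2/2)\le\lambda$. For $|P|\le\rho$, it then follows from (\ref{e:HJ}), (\ref{e:smooth}) and (\ref{e:S1}) that
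\begin{equation}\label{e:HJ1}
\partial_tv_P+(T_\varepsilon+S_1)(t,q,P+\nabla v_P)\le T_\varepsilon(t,P)\quad\hbox{a.e.}
\end{equation}

\noindent{\bf Step 3}.\quad{\it Making the Hamiltonian independent of time for large $p$.}
Put
$$
H_0(p)=\frac13\int_0^3T_\varepsilon(t,p)\,dt .
$$
This is a quadratic form with Hessian at least $\varepsilon$. Let $\chi$ be a cutoff function on $\R$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $0<\nu<1$ define
$$
\chi_\nu(p)=\chi\Big(\nu\log\frac{|p|}{2\rho}\Big),\qquad S_2(t,p)=\chi_\nu(p)\big(T_\varepsilon(t,p)-H_0(p)\big),\qquad S=S_1+S_2,
$$
with $\chi_\nu(0)=1$. For $|p|\le2\rho$ we have $H_0+S=T_\varepsilon+S_1$. For $|p|\ge2\rho$ we have $S_1=0$, and the bounds $|D^j\chi_\nu(p)|\le C\nu|p|^{-j}$, $j=1,2$, give
$$
D_p^2(H_0+S)=\chi_\nu D_p^2T_\varepsilon+(1-\chi_\nu)D^2H_0+O(\nu).
$$
Fix $\nu$ so small that $D_p^2(H_0+S)\ge\varepsilon/2$ everywhere. The function $S$ is bounded and is smooth for $t\notin\Z$. It vanishes for $|p|\ge\rho_1:=2\rho e^{1/\nu}$.

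For $P\in\R^d$ define
$$
V_P(t,q)=-\int_0^tS_2(\tau,P)\,d\tau+\begin{cases}v_P(t,q),&|P|\le\rho,\\0,&|P|>\rho.\end{cases}
$$
These functions have a common Lipschitz constant, $V_P(0,\cdot)=0$, and $V_P(3,\cdot)\ge0$ because $\int_0^3S_2\,dt=0$. By (\ref{e:HJ1}) if $|P|\le\rho$, and by (\ref{e:S1}) otherwise,
\begin{equation}\label{e:HJ2}
\partial_tV_P+(H_0+S)(t,q,P+\nabla V_P)\le H_0(P)\quad\hbox{a.e.}
\end{equation}

Since $\beta_i\ne0$, the average of $\widetilde R_i(\ell(t,q,p))$ over $q\in\mathcal C_N$ tends to $\langle\widetilde R_i\rangle$ as $N\to\infty$, uniformly in $(t,p)$. Consequently
$$
\overline S(t)=\lim_{N\to\infty}\frac1{(2N)^d}\int_{\mathcal C_N\times\R^d}S(t,q,p)\,dq\,dp
$$
exists uniformly in $t$ and is bounded. By (\ref{e:mu0}) and $\int_0^3S_2\,dt=0$,
\begin{equation}\label{e:Sbar}
\int_0^3\overline S(t)\,dt=\rho^d\mu_0>0 .
\end{equation}

\noindent{\bf Step 4}.\quad{\it Cutting off in $t$ and $q$.}
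Let $K_1=\sup|S|>0$. Let $\alpha$ be a cutoff function compactly supported in $(0,3)\setminus\{1,2\}$, to be chosen later, and put
$$
\sigma=\frac{K_1}3\int_0^3(1-\alpha)\,dt\in(0,K_1].
$$
On $[0,3]\times\R^d$ define
$$
\widehat V_P(t,q)=\min\Big\{V_P(t,q)+\int_0^t\big(\sigma-K_1(1-\alpha)\big)d\tau,\;K_1(3-t)\Big\}.
$$
This function vanishes at $t=0$ and at $t=3$, and we extend it by zero to all $t\in\R$. We claim that
\begin{equation}\label{e:HJ3}
\partial_t\widehat V_P+(H_0+\alpha S)(t,q,P+\nabla\widehat V_P)\le H_0(P)+\sigma\quad\hbox{a.e. on }[0,3]\times\R^d .
\end{equation}
The first function in the minimum satisfies this inequality by (\ref{e:HJ2}) and $\alpha S\le S+K_1(1-\alpha)$. The second satisfies it because $\alpha S\le K_1$. Almost everywhere the differential of the minimum is that of one of the two functions, which proves the claim.

For $N\ge2$ choose a cutoff function $\zeta_N(q)$ equal to $1$ on $\mathcal C_N$ and supported in $\mathcal C_{N+1}$, with gradient bounded independently of $N$. Put
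$$
Z=[0,3]\times\mathcal C_{N+1},\qquad U_P=\zeta_N\widehat V_P .
$$
The functions $\widehat V_P$ are bounded and Lipschitz uniformly in $P$ and $\alpha$. So the $U_P$ have a Lipschitz constant $L$ independent of $P$, $\alpha$ and $N$. Hence there is $C_1>0$, independent of $\alpha$ and $N$, such that for $|P|\le\rho_1+1$
\begin{equation}\label{e:shell}
\partial_tU_P+(H_0+\alpha\zeta_NS)(t,q,P+\nabla U_P)\le H_0(P)+C_1\quad\hbox{a.e. on }Z .
\end{equation}

We now make the remaining choices, in the following order. First take a compactly supported cutoff function $\theta(p)$ equal to $1$ for $|p|\le\rho_1+1+L$ and satisfying $(C_1+2K_1)\|D^2\theta\|\le\varepsilon/4$. A sufficiently dilated bump function will do. Next, using (\ref{e:Sbar}), take $\alpha$ so close to $1$ in $L^1([0,3])$ that
\begin{equation}\label{e:gain}
\int_0^3\alpha\overline S\,dt-10\sigma\int\theta\,dp>0 .
\end{equation}
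Finally, for each $N$ take a smooth function $\psi_N(t,q)$ supported in $[-1,4]\times\mathcal C_{N+2}$, with $0\le\psi_N\le C_1+2K_1$, such that
$$
\psi_N\ge2\sigma\hbox{ on }Z,\qquad\psi_N\ge C_1+\sigma\hbox{ on }[0,3]\times(\mathcal C_{N+1}\setminus\mathcal C_N),\qquad\psi_N\le2\sigma\hbox{ on }\R\times\mathcal C_{N-1}.
$$
Define
$$
W(t,q,p)=\alpha(t)\zeta_N(q)S(t,q,p)-\psi_N(t,q)\theta(p).
$$
It is smooth and compactly supported. Since $H_0+\alpha\zeta_NS$ is a convex combination of $H_0$ and $H_0+S$, we have $D_p^2(H_0+W)\ge\varepsilon/4$, which is (a). Property (c) is clear. Since $\theta(P+\nabla U_P)=1$ for $|P|\le\rho_1+1$, property (d) follows from (\ref{e:HJ3}) for $q\in\mathcal C_N$ and from (\ref{e:shell}) on the rest of $Z$. The set $\mathcal C_{N+2}\setminus\mathcal C_{N-1}$ has measure $O(N^{d-1})$, so $\liminf_{N\to\infty}(2N)^{-d}\int W$ is at least the left side of (\ref{e:gain}). Thus (b) holds for large $N$.
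\end{proof}

\subsection{Inserting the model into a Finsler metric}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By the existence of convex normal neighbourhoods, a sufficiently small ball $B$ about $x_0$ has the following two properties. It lies in a contractible open subset $O$ of the interior of $M$ such that any two points of $B$ are joined by a minimizing geodesic in $O$. Moreover $d_F$ is smooth near $\partial B\times\{x_0\}$. Fix the data of Proposition~\ref{prop:plug} for $d=n-1$.

\medskip
\noindent{\bf Step 1}.\quad{\it Construction of $F'$, and proof of (i) and (iii).}
Take a unit vector $v_0$ and a unit covector $\xi_0$ at $x_0$ with $\xi_0(v_0)=1$. Choose coordinates $x=(t,q)\in\R\times\R^d$ centred at $x_0$, with $\partial_t=v_0$ and $dt=\xi_0$ at $x_0$. Denote the dual fibre coordinates by $(E,p)$. The hyperplane $\{E=1\}$ supports $D^*_{x_0}F$ at $(1,0)$. By the implicit function theorem there are $r_0>0$ and $r_1\in(0,1)$ such that, inside
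$$
\mathcal N=\{(x,E,p)\,|\,|x|<r_0,\;|E-1|<r_1,\;|p|<r_0\},
$$
the dual unit ball bundle is given by $E+h(x,p)\le1$, where $h$ is smooth and $|h|<r_1/2$. The function $h(0,\cdot)$ vanishes to first order at $p=0$ and has positive definite Hessian there. After a linear change of the coordinates $q$, and a new choice of $r_0$, we may therefore assume that
\begin{equation}\label{e:h}
h(x,p)=H_0(p)+O(|p|^3+|x|).
\end{equation}

For small $\delta>0$ put
$$
w_\delta(t,q,p)=\delta^2W\Big(\frac t{\delta^3},\frac q{\delta^4},\frac p\delta\Big),\qquad
Z_\delta=\Big\{(t,q)\,\Big|\,\Big(\frac t{\delta^3},\frac q{\delta^4}\Big)\in Z\Big\}.
$$
On the support of $w_\delta$ we have $|x|=O(\delta^3)$ and $|p|=O(\delta)$, and on $Z_\delta$ we have $|x|=O(\delta^3)$. Inside $\mathcal N$ replace the dual unit ball bundle by
\begin{equation}\label{e:new}
E+h(x,p)+w_\delta(x,p)\le1 .
\end{equation}
Make the symmetric change in the fibrewise opposite set $-\mathcal N$, which is disjoint from $\mathcal N$. On the support of $w_\delta$,
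$$
D_p^2(h+w_\delta)=D_p^2(H_0+W)+O(\delta),
$$
where the right side is evaluated at the rescaled point. This is positive definite for small $\delta$, by (a) and compactness. So each new fibre is bounded by a smooth closed hypersurface of positive curvature, and is convex by Hadamard's theorem. The new fibres are symmetric and depend smoothly on $x$. They are thus the dual unit balls of a Finsler metric $F'$.

Since $w_\delta=O(\delta^2)$, property (i) holds for small $\delta$. By (\ref{e:HT}) and (b),
$$
\vol(B,F')-\vol(B,F)=-\frac2{\kappa_n}\int w_\delta\,dx\,dp<0,
$$
which is (iii).

\medskip
\noindent{\bf Step 2}.\quad{\it For small $\delta$, every path in $B$ joining two points $y,y'\in\partial B$ has $F'$-length at least $d_F(y,y')$.}
Let $u=d_F(y,\cdot)$ and $\xi=du(x_0)$. Then $\xi$ is a unit covector, $du(x)\in D^*_xF$ a.e., and
\begin{equation}\label{e:du}
du(x)=\xi+O(\delta^3)\qquad\hbox{for }x\in Z_\delta .
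\end{equation}
This estimate and those below are uniform in $y\in\partial B$. We shall find a Lipschitz function $u'$, equal to $u$ outside $Z_\delta$, with $du'(x)\in D_x^*F'$ a.e. By (c), $D_x^*F\subset D_x^*F'$ for $x\notin Z_\delta$, so only points of $Z_\delta$ have to be considered.

Suppose first that $\xi=(E,\delta P)\in\mathcal N$ with $|P|\le\rho_1+1$. By (\ref{e:h}), $E=1-\delta^2H_0(P)+O(\delta^3)$. Define
$$
u'(t,q)=u(t,q)+\delta^5U_P\Big(\frac t{\delta^3},\frac q{\delta^4}\Big).
$$
At almost every $x\in Z_\delta$, (\ref{e:du}) gives $du'=(E',p')\in\mathcal N$ with
$$
E'=1+\delta^2\big(\partial_tU_P-H_0(P)\big)+O(\delta^3),\qquad p'=\delta(P+\nabla U_P)+O(\delta^3).
$$
Here $U_P$, and $W$ below, are evaluated at the rescaled point. By (\ref{e:h}) and (d),
\begin{eqnarray*}
&&E'+h(x,p')+w_\delta(x,p')\\
&=&1+\delta^2\Big(\partial_tU_P+H_0(P+\nabla U_P)+W(\cdot,P+\nabla U_P)-H_0(P)\Big)+O(\delta^3)\\
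&\le&1-\sigma\delta^2+O(\delta^3).
\end{eqnarray*}
So $du'$ satisfies (\ref{e:new}) for small $\delta$.

If $-\xi$ has the above form, we apply the same construction to $-u$ and change the sign of the result.

In the remaining case take $u'=u$. For $x\in Z_\delta$, neither of the unit covectors $\pm du(x)$ lies in $\mathcal N\cap\{|p|<\delta\rho_1\}$. Indeed, such a covector has $E=1+O(\delta^2)$, and (\ref{e:du}) would then put us in one of the two previous cases. By (c), $du(x)\in D_x^*F'$.

In all cases, mollification and the continuity of $F'$ show that $u'$ increases along any path in $B$ by at most the $F'$-length of the path. Since $u'(y')-u'(y)=d_F(y,y')$, Step 2 follows.

\medskip
\noindent{\bf Step 3}.\quad{\it Proof of (ii).}
Let $\gamma$ have its endpoints outside ${\rm Int}(B)$, and let $B_0\subset{\rm Int}(B)$ be a compact set outside which $F'=F$. By uniform continuity, only finitely many components of $\gamma^{-1}({\rm Int}(B))$ meet $\gamma^{-1}(B_0)$. The corresponding subarcs lie in $B$ and have their endpoints on $\partial B$. Replace each of them by a minimizing $F$-geodesic in $O$. The resulting path $\bar\gamma$ is homotopic to $\gamma$ with fixed endpoints. Step 2, together with $F'=F$ along the rest of $\gamma$, gives $L_F(\bar\gamma)\le L_{F'}(\gamma)$.
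\end{proof}

\section{Proofs of Theorem~\ref{th:flat} and Corollary~\ref{cor:tori}}\label{sec:4}

The passage from metrics to surfaces by means of distance-like functions is the method of \cite{Gr83, BI02}. We give the short argument needed here.

\begin{proof}[Proof of Theorem~\ref{th:flat}]
Apply Theorem~\ref{th:main} to the Euclidean metric $F$ on $\R^n$, with $x_0=0$ and $\epsilon=1/2$. Put $\Delta=2B$, and choose $\tau\in(0,1)$ such that
\begin{equation}\label{e:tau}
(1+\tau)^n\,\vol(\Delta,F')<(1-\tau)\,\vol(\Delta,F).
\end{equation}
Choose Euclidean unit vectors $\xi_1,\dots,\xi_m$ with ${\rm Leb}({\rm conv}\{\pm\xi_1,\dots,\pm\xi_m\})\ge(1-\tau)\kappa_n$.

By Theorem~\ref{th:main}(ii), the function $x\mapsto\xi_j\cdot x$ is $1$-Lipschitz with respect to $d_{F'}$ on $\R^n\setminus{\rm Int}(B)$. Hence
$$
x\mapsto\inf_{y\notin{\rm Int}(B)}\big(\xi_j\cdot y+d_{F'}(y,x)\big)
$$
is a $1$-Lipschitz extension of it to $(\R^n,d_{F'})$. Convolve this extension with a nonnegative even mollifier of small support. Such a convolution preserves linear functions, and $F'$ is continuous. We thus obtain a smooth function $u_j$ with
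$$
u_j(x)=\xi_j\cdot x\quad\hbox{near }\partial\Delta,\qquad|du_j(v)|\le(1+\tau)F'(v)\quad\forall v\in T\Delta .
$$
Let $N=n+m$, and define embeddings $\iota_0,\iota_1:\Delta\to\ell_\infty^N$ by
$$
\iota_0(x)=\Big(\frac x2,\;\xi_1\cdot x,\dots,\xi_m\cdot x\Big),\qquad\iota_1(x)=\Big(\frac x2,\;u_1(x),\dots,u_m(x)\Big).
$$
Then $\Delta_0=\iota_0(\Delta)$ is flat, and $\Delta_1=\iota_1(\Delta)$ is a graph over it which coincides with it near the boundary.

Since $F'\ge F/2$, we have $\|d\iota_1(v)\|_\infty\le(1+\tau)F'(v)$. So the area of $\Delta_1$ is at most the left side of (\ref{e:tau}). The dual unit ball of the norm $\|\iota_0(\cdot)\|_\infty$ contains all $\pm\xi_j$. So the area of $\Delta_0$ is at least the right side of (\ref{e:tau}).
\end{proof}

\begin{remark}
The inequality between the two areas is strict, so it survives any sufficiently small change of the ambient norm. Theorem~\ref{th:flat} therefore also holds for some norm on $\R^N$ whose unit sphere is smooth and positively curved.
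\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:tori}]
{\bf (i)} Apply Theorem~\ref{th:main} to the standard flat metric $F$ on $\mathbb T^n$. Let $x\in\R^n$ project to a point outside $B$. Property (ii) gives $\tilde d_{F'}(x,x+v)\ge|v|$ for all $v\in\Z^n$. Hence $\|v\|_{F'}\ge|v|$ for $v\in\Z^n$, and by homogeneity and continuity for all $v\in\R^n$. It follows that
$$
\vol(\mathbb T^n,F')<\vol(\mathbb T^n,F)\le\vol(\mathbb T^n,\|\cdot\|_{F'}).
$$

\noindent{\bf (ii)} Given $F$ and $\epsilon>0$, take $F'$ as in Theorem~\ref{th:main}, with $B$ inside a contractible open set. Every noncontractible loop passes through a point outside $B$, which we take as its base point. By Theorem~\ref{th:main}(ii) its $F'$-length is at least ${\rm sys}(F)$. Thus ${\rm sys}(F')\ge{\rm sys}(F)$, whereas $F'$ has strictly smaller volume than $F$.
\end{proof}

\end{document}
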